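\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\nh}{\nabla^{\mathrm h}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title[Calder\'on problem for functions of the Laplacian]{Anisotropic Calder\'on problem for functions of the Laplacian on complete Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Choulli and Ouhabaz showed that local data for a fractional power of $\Delta_g$ determine a complete Riemannian manifold. We replace the power by an unknown function $\psi$, holomorphic and polynomially bounded in an arbitrarily thin sector, and we recover both the manifold and the operator $\psi(\Delta_g)$. The only other requirement is that $\psi$ is not exponentially close to a polynomial (to a polynomial divided by $t$ for surfaces). Examples show that these restrictions cannot be dropped. The result covers every unbounded Bernstein function other than the multiples of $t$.
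\end{abstract}

\subjclass[2020]{35R30, 35R11, 58J32}
\keywords{Anisotropic Calder\'on problem, Bernstein function, functions of bounded type, local source-to-solution operator.}
\maketitle

\section{Introduction}

All manifolds in this paper are smooth, connected, without boundary and of dimension $n\ge2$. If $(M,g)$ is complete, its nonnegative Laplace-Beltrami operator $\Delta_g$ is selfadjoint on $L^2(M,d\mu_g)$, and $\psi(\Delta_g)$ is given by the spectral theorem.

We call a locally bounded Borel function $\psi:[0,\infty)\to\mathbb C$ \emph{admissible} if, for large $t$, it coincides with a function that is holomorphic and polynomially bounded in some truncated sector
\[
\Sigma=\{z\in\mathbb C;\ |z|>R_0,\ |\arg z|<\theta_0\}.
\]
The domain of $\psi(\Delta_g)$ then contains $C_0^\infty(M)$. Put $d_2=1$ and $d_n=0$ for $n\ge3$, and let
\[
\mathcal P_n=t^{-d_n}\,\mathbb C[t].
\]
We write $\chi_O$ for restriction to an open set $O$. Here is our main result.

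\begin{theorem}\label{main}
Let $(M_j,g_j)$, $j=1,2$, be complete Riemannian manifolds having a nonempty open subset $(O,g)$ in common. Let $\psi_1,\psi_2$ be admissible functions such that
\begin{equation}\label{data}
\chi_O\psi_1(\Delta_{g_1})f=\chi_O\psi_2(\Delta_{g_2})f,\quad f\in C_0^\infty(O).
\end{equation}
Suppose that one of the following conditions holds.

\noindent{\rm(a)} There are no $p\in\mathcal P_n$ and $c>0$ with $\psi_1(t)-p(t)=O(e^{-c\sqrt t})$ as $t\to\infty$.

\noindent{\rm(b)} $\psi_1=\psi_2$ and, for each $p\in\mathcal P_n$, the sufficiently large solutions $t$ of $\psi_1(t)=p(t)$ satisfy $\sum t^{-1/2}<\infty$.

\noindent Then there is an isometry $F$ from $(M_1,g_1)$ onto $(M_2,g_2)$ which is the identity on $O$. Moreover $\psi_1(\Delta_{g_1})=\psi_2(\Delta_{g_1})$.
\end{theorem}

For instance, (a) holds as soon as $|\psi_1(t)|$ is comparable at infinity to a noninteger power of $t$, while (b) allows symbols such as $e^{-t}$. In Section \ref{comments} we show that the exponent $1/2$ is optimal in both conditions, that surfaces do need the larger class $\mathcal P_2$, and that symbol estimates cannot replace the bound in a sector.

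Theorem \ref{main} can be restated for source-to-solution operators. Consider a nonzero Bernstein function
\[
\varphi(t)=c_0+c_1t+\int_0^\infty(1-e^{-st})\,d\varrho(s),\qquad c_0,c_1\ge0,\quad\varrho\ge0,
\]
so that $-\varphi(\Delta_g)$ generates a subordinate Brownian motion (see \cite{SSV}). Following \cite{CO}, we take the sources in $\tilde{\mathcal D}_0=\Delta_gC_0^\infty(O)$. For $f=\Delta_gv\in\tilde{\mathcal D}_0$, the unique solution of $\varphi(\Delta_g)u=f$ orthogonal to $\ker\Delta_g$ is
\[
\varphi(\Delta_g)^{-1}f=\psi(\Delta_g)v,\qquad \psi(t)=t/\varphi(t),\quad\psi(0)=0 .
\]

\begin{corollary}\label{bern}
Let $(M_j,g_j)$ and $O$ be as in Theorem \ref{main}, and let $\varphi_1,\varphi_2$ be nonzero Bernstein functions. Suppose that $\varphi_1$ is unbounded and is not a multiple of $t$. If
\[
\chi_O\varphi_1(\Delta_{g_1})^{-1}f=\chi_O\varphi_2(\Delta_{g_2})^{-1}f,\quad f\in\tilde{\mathcal D}_0,
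\]
then the manifolds are isometric and $\varphi_1=\varphi_2$ on the nonzero spectrum of $\Delta_{g_1}$.
\end{corollary}

The multiples of $t$ must be excluded, because their data on $\tilde{\mathcal D}_0$ depend only on $(O,g)$. The case $\varphi_1=\varphi_2=t^\alpha$, $0<\alpha<1$, is the main theorem of Choulli and Ouhabaz \cite{CO}. It had been proved for closed manifolds by Feizmohammadi, Ghosh, Krupchyk and Uhlmann \cite{FGKU}, after the work of Feizmohammadi \cite{Fe}. Since then a potential has been added on closed manifolds \cite{FKU}, and space-time fractional diffusion has been treated on complete manifolds \cite{LW}. Some other explicit symbols, among them logarithmic ones, are considered in \cite{DGP,Pr}. Unique continuation for translation invariant L\'evy operators is studied in \cite{BS}. We know of no earlier determination result for a general or unknown symbol.

The proofs in \cite{CO,FGKU} recover the local heat kernel by a moment argument that depends on the exact form of $t^{\alpha}$. No such argument is available here: for $\psi(t)=(1+t)^{-1}$, the data \eqref{data} are those of the classical Calder\'on problem at one frequency. We show instead that \eqref{data} always contains the data of a classical problem whose frequency is a bounded operator.

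Let $\mathcal H$ be a real Hilbert space, $A\in\mathscr B(\mathcal H)$ and $\beta\in\mathcal H$. An \emph{$(A,\beta)$-kernel} on $(M,g)$ is an $\mathcal H$-valued distribution $G$ on $M\times M$ such that
\[
(\Delta_{g,x}-A)G=(\Delta_{g,y}-A)G=\delta(x,y)\beta,
\]
where $\delta(x,y)$ is the kernel of the identity. No condition is imposed at infinity.

\begin{theorem}\label{kernel}
Let $(M_j,g_j)$ and $O$ be as in Theorem \ref{main}, and let $G_j$ be an $(A,\beta)$-kernel on $(M_j,g_j)$, where $A^{d_n}\beta\ne0$. If $G_1=G_2$ on $O\times O$ off the diagonal, then there is an isometry from $(M_1,g_1)$ onto $(M_2,g_2)$ which is the identity on $O$.
\end{theorem}

The closest result is the recent solution by OpenAI \cite{OA} of the smooth anisotropic Calder\'on problem, for compact manifolds with boundary, $n\ge3$ and zero frequency. The scheme of our proof of Theorem \ref{kernel} is that of \cite{OA}. One continues a mixed Green kernel from a cross, uses its flux to transfer solutions, and shrinks the spheres of integration by a bootstrap argument. A mixed kernel is also used in \cite{CJLT} for potentials, and the use of Green functions to label points comes from \cite{LTU,LU}. The statements of \cite{OA} do not cover operator frequencies, surfaces or noncompact manifolds, so we give a full proof. The key estimate of \cite{OA} rests on spherical harmonics. Ours comes from a multiplier identity for an ultrahyperbolic equation, in the spirit of the Pestov identity.

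\section{Proof of the main results}

The classical facts (F1)--(F6) used below are stated in Appendix \ref{app}.

\subsection{Symbols of bounded type: an abstract setting}

Let $\mathcal N$ be the field of quotients of bounded holomorphic functions on $\mathbb C\setminus[0,\infty)$. In this subsection a measure is a complex measure $m$ on $[0,\infty)$ such that $|m|$ has finite moments of all orders. By (F1),
\[
\hat m(z)=\int\frac{dm(t)}{t-z}
\]
belongs to $\mathcal N$. We say that $m$ \emph{has a gap} if $\int\cos(s\sqrt t)\,dm(t)=0$ for all small $s$.

A meromorphic function on $\Sigma\setminus\mathbb R$ is \emph{negligible} if, for some $c>0$, it is $O(e^{-c\sqrt{|z|}})$ at infinity on the ray $\arg z=\vartheta$ for almost every $\vartheta\in(-c,c)$. Taking $\vartheta$ small in (F3), we see that a negligible function remains negligible after multiplication by an element of $\mathcal N$, and that $0$ is the only negligible element of $\mathcal N$.

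\begin{lemma}\label{type}
Let $\psi_1,\dots,\psi_J$ be admissible and let $m_j^\iota$, $1\le j\le J$, $\iota\in I$, be measures. Suppose that each $m_j^\iota$ and each $\mu^\iota=\sum_j\psi_jm_j^\iota$ has a gap, and that the $J$ families $(\hat m_j^\iota)_{\iota\in I}$ are linearly independent over $\mathcal N$. Then there are $\Psi_j\in\mathcal N$ such that $\psi_j-\Psi_j$ is negligible and
\begin{equation}\label{rel}
\hat\mu^\iota=\sum_j\Psi_j\hat m_j^\iota,\quad\iota\in I .
\end{equation}
\end{lemma}

\begin{proof}
For $\Im\xi>0$ we have
\[
\hat m(\xi^2)=\frac i\xi\int_0^\infty e^{is\xi}\int\cos(s\sqrt t)\,dm(t)\,ds .
\]
So if $m$ has a gap, then on each nonreal ray $\hat m=O(e^{-c\sqrt{|z|}})$ for some $c>0$. Consider
\[
E^\iota(z)=\sum_j\psi_j(z)\hat m_j^\iota(z)-\hat\mu^\iota(z)=\sum_j\int\frac{\psi_j(z)-\psi_j(t)}{t-z}\,dm_j^\iota(t).
\]
The second expression shows that $E^\iota$ is holomorphic and polynomially bounded in a smaller closed truncated sector. The first shows that it is $O(e^{-c\sqrt{|z|}})$ on the two boundary rays. By the Phragm\'en-Lindel\"of principle $e^{c\sqrt z}E^\iota$ is bounded, so $E^\iota$ is negligible.

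Choose $J$ indices $\iota$ with $\det(\hat m_j^\iota)\ne0$. Solving the corresponding equations for $\psi_j$ by Cramer's rule gives $\Psi_j\in\mathcal N$ with $\psi_j-\Psi_j$ negligible. For every $\iota$, the difference of the two sides of \eqref{rel} is now a negligible element of $\mathcal N$, hence zero.
\end{proof}

\subsection{From the symbol to a differential equation: a contour formula}

Let $\psi$ be admissible and let $\Psi\in\mathcal N$ be such that $\psi-\Psi$ is negligible. By (F2), $\Psi$ is bounded on the circle $|z|=R$ for almost every $R>0$. For such $R$ define $\Phi_R(t),\beta_R\in\ell^2$ by their components
\begin{align*}
\Phi_R(t)_k&=\frac1{2\pi i}\oint_{|z|=R}\frac{\Psi(z)-\psi(t)}{t-z}\,(z-R)\Big(\frac z{2R}\Big)^kdz,\quad t\ge0,\\
(\beta_R)_k&=\frac1{2\pi i}\oint_{|z|=R}\Psi(z)(z-R)\Big(\frac z{2R}\Big)^kdz,\quad k\ge0,
\end{align*}
and set $(A_Rv)_k=2Rv_{k+1}$. We regard the complex space $\ell^2$ as a real Hilbert space.

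\begin{lemma}\label{contour}
{\rm(i)} On any complete manifold, the Schwartz kernel of $\Phi_R(\Delta_g)$ is an $(A_R,\beta_R)$-kernel.

\noindent{\rm(ii)} Let $d\in\{0,1\}$. If $A_R^d\beta_R=0$ for almost every $R$, then $z^d\Psi$ is a polynomial and $\psi(t)-\Psi(t)=O(e^{-c\sqrt t})$ for some $c>0$.
\end{lemma}

\begin{proof}
(i) We have $|z-R|\le2|z-t|$ for $|z|=R$ and $t\ge0$. For $t>R$ the term containing $\psi(t)$ integrates to zero. Thus $\Phi_R$ is bounded. Cauchy's theorem gives $(t-A_R)\Phi_R(t)=\beta_R$, which proves (i).

(ii) The hypothesis says that $z^d(z-R)\Psi$ has no negative Fourier coefficients on $|z|=R$. It is therefore the boundary value of a bounded holomorphic function in the disc. By boundary uniqueness near $z=-R$, this function equals $z^d(z-R)\Psi$ in the slit disc. As $R$ is arbitrarily large, $z^d\Psi$ is entire, and by (F4) it is $O(e^{C\sqrt{|z|}})$. Since $\psi-\Psi$ is negligible, $z^d\Psi$ is polynomially bounded on two rays $\arg z=\pm\vartheta$. The Phragm\'en-Lindel\"of principle shows first that it is a polynomial, and then that the decay of $\psi-\Psi$ on these rays persists between them.
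\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{bern}}

We take Theorem \ref{kernel} for granted in this subsection. Let $I$ be the set of pairs $\iota=(f,f')$ of functions in $C_0^\infty(O)$ with disjoint supports. With $E_j$ the spectral resolution of $\Delta_{g_j}$, put $m_j^\iota=(-1)^j(E_j(\cdot)f,f')$. By finite speed of propagation, for small $s$ the function $\cos(s\Delta_{g_j}^{1/2})f$ lies in $C_0^\infty(O)$, does not depend on $j$ and vanishes on $\supp f'$. Hence $m_j^\iota$ has a gap, and so does $\psi_1m_1^\iota+\psi_2m_2^\iota$, by \eqref{data}.

Suppose first that the families $(\hat m_1^\iota)$ and $(\hat m_2^\iota)$ are dependent over $\mathcal N$. Then, for a suitable $z<0$, the kernels of $(\Delta_{g_j}-z)^{-1}$ are proportional on $O\times O$ off the diagonal. They have the same leading singularity, so they are equal there. Theorem \ref{kernel} applies with $\mathcal H=\mathbb R$, $A=z$ and $\beta=1$.

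Suppose next that they are independent. Lemma \ref{type} gives $\Psi_1,\Psi_2$, and we form $\Phi_{j,R}$ and $\beta_{j,R}$. Integrating \eqref{rel} over $|z|=R$ against $(z-R)z^k$, we get $\sum_j\int\Phi_{j,R}\,dm_j^\iota=0$. So the kernels of $\Phi_{j,R}(\Delta_{g_j})$ agree on $O\times O$ off the diagonal. Comparing their singularities by (F6), we find $\beta_{1,R}=\beta_{2,R}$. Theorem \ref{kernel} provides the isometry unless $A_R^{d_n}\beta_{j,R}=0$ for almost every $R$. In that case Lemma \ref{contour}(ii) gives $\Psi_j\in\mathcal P_n$ and shows that (a) fails.

We check that (b) is then impossible too. Under (b), $\Psi_1-\Psi_2$ is negligible, so $\Psi_1=\Psi_2=:p$. Let $m=m_1^\iota+m_2^\iota$. By \eqref{rel}, the Cauchy transform of $(t^{d_n}\psi_1-t^{d_n}p)m$ is a polynomial, so this measure vanishes. Thus, outside a bounded set, $m$ is carried by points $t_i$ with $\sum t_i^{-1/2}<\infty$. The function
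\[
\Theta_k(\xi)=\prod_{i\ge k}\frac{\sin(\pi\xi/\sqrt{t_i})}{\pi\xi/\sqrt{t_i}}
\]
is the Fourier transform of an even probability measure supported in $|s|\le\pi\sum_{i\ge k}t_i^{-1/2}$. For large $k$, the measure $\Theta_k(\sqrt t)m$ has a gap and bounded support. Its cosine transform is entire, so the measure is zero. Letting $k\to\infty$ gives $m=0$ for every $\iota$, contrary to independence. The isometry therefore exists in all cases.

It remains to show that $\psi=\psi_1-\psi_2$ satisfies $\psi(\Delta)=0$, where $\Delta=\Delta_{g_1}$. We now know that $\chi_O\psi(\Delta)f=0$ for $f\in C_0^\infty(O)$. Apply Lemma \ref{type} with $J=1$. The kernel of $\Phi_R(\Delta)$ vanishes on $O\times O$ off the diagonal, so $\beta_R=0$ and $\Psi$ is a polynomial $p$. As above, $(\psi-p)m_1^\iota=0$. Put $Z=(\psi-p)(\Delta)e^{-\Delta}$. The smooth kernel of $Z^*Z$ vanishes on $O\times O$, so $Z=0$ on $C_0^\infty(O)$. For $u\in L^2(M_1)$, the function $\cosh(s\sqrt\Delta)Z^*u$ is harmonic on $M_1\times\mathbb R$ and vanishes on $O\times\mathbb R$, hence everywhere. Thus $Z=0$, that is, $\psi(\Delta)=p(\Delta)$. This differential operator vanishes on $O$, so $p=0$. Theorem \ref{main} follows. \qed

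\begin{proof}[Proof of Corollary \ref{bern}]
Since $\Re\varphi_j(z)\ge\varphi_j(\Re z)$ for $\Re z>0$, the functions $\psi_j=t/\varphi_j$ are admissible. The function $\psi_1$ is positive on $(0,\infty)$, nondecreasing and $o(t)$. If (a) failed, we would therefore have $\psi_1=c+c'/t+O(t^{-\infty})$ with $c>0$ and $c'$ real, whence
\[
\varphi_1(t)-\frac tc=-\frac{c'}{c^2}+\frac{c'^2}{c^3t}+O(t^{-2}).
\]
The left side is $\varphi_1$ minus its linear term, so it is nonnegative and nondecreasing. This forces $c'=0$ and then $\varphi_1=t/c$, which is excluded. So Theorem \ref{main} applies.
\end{proof}

\subsection{Continuation of kernels from a cross}

We turn to Theorem \ref{kernel}. From now on $P_j=\Delta_{g_j}-A$. A \emph{bisolution} is an $\mathcal H$-valued function $K(x,y)$ with $P_{1,x}K=P_{2,y}K=0$. Since $P_{1,x}+P_{2,y}$ is elliptic, bisolutions are smooth and have the unique continuation property.

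Let $\omega,U'$ be nonempty open subsets of a bounded connected open set $U\subset\mathbb R^n$. We say that $(\omega,U',U)$ \emph{has exponent} $\theta\in(0,1)$ for a metric if there are $\chi\in C_0^\infty(U)$ and a Carleman weight $\phi$ near $\supp\chi$ (see (F5)) such that
\[
\phi\le1\text{ on }\supp\chi,\quad\supp d\chi\subset\omega\cup\{\phi<0\},\quad\chi=1\text{ and }\phi\ge\theta\text{ on }U'\setminus\omega .
\]

\begin{lemma}\label{cross}
Let $(\omega_j,U_j',U_j)$ have exponent $\theta_j$ for $g_j$, where $\theta_1+\theta_2>1$. If $K$ is a square integrable bisolution on $(U_1\times\omega_2)\cup(\omega_1\times U_2)$, then there is a bisolution $\tilde K$ on $U_1'\times U_2'$ that equals $K$ where both are defined, and $\|\tilde K\|_{L^2}\le C\|K\|_{L^2}$. The constant is uniform under small perturbations of the metrics and for bounded $\|A\|$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be a Hilbert space and let $0\le S\le1$ be an injective operator on it. Denote by $\mathcal K_a$ the completion of $\mathcal K$ for $\|S^a\cdot\|$. Suppose that $A$ acts boundedly on $\mathcal K_0$ and $\mathcal K_1$, hence by interpolation on $\mathcal K_a$ for $0\le a\le1$. We claim that, if $(\omega,U',U)$ has exponent $\theta$, each $\mathcal K_1$-valued solution of $\Delta_gv=Av$ in $U$ satisfies
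\begin{equation}\label{two}
\|S^{1-\theta}v\|_{L^2(U')}\le C\big(\|v\|_{L^2(\omega)}+\|Sv\|_{L^2(U)}\big).
\end{equation}
First let $S$ be invertible. By the spectral theorem we may use (F5) with $\tau=\tau_0-\log S$. For the weight $\mathsf w=(e^{-\tau_0}S)^{1-\phi}$ this gives
\[
\tau_0\|\mathsf w\chi v\|\le C\|\mathsf w\chi Av\|+C\|\mathsf w[\Delta_g,\chi]v\| .
\]
The contribution of $\{\phi\ge0\}$ to the first term on the right is absorbed when $\tau_0$ is large. We have $\mathsf w\le1$ on $\supp\chi$, and $\mathsf w\le S$ where $\phi<0$. By Caccioppoli's inequality, the remaining terms are bounded by the right side of \eqref{two}. This proves \eqref{two}. For general $S$, replace $\mathcal K$ by $\mathcal K_1$ with the squared norm $\|Su\|^2+\inf_{u=u'+u''}(\|u'\|^2+k\|Su''\|^2)$. This norm is equivalent to $\|Su\|$, it is given by a function of $S$, and $A$ is bounded for it uniformly in $k$. Now let $k\to\infty$.

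Take for $\mathcal K$ the space of solutions of $P_1u=0$ in $L^2(U_1;\mathcal H)$, with $\|Su\|=\|u\|_{L^2(\omega_1)}$. Then $\mathcal K_1$ is a closed $A$-invariant subspace of $L^2(\omega_1;\mathcal H)$. The function $v(y)=K(\cdot,y)|_{\omega_1}$ takes values in $\mathcal K_1$ on $\omega_2$. By unique continuation in the quotient space, it does so on $U_2$. By \eqref{two}, $v\in L^2(U_2';\mathcal K_{1-\theta_2})$.

Now use \eqref{two} in the variable $x$, with a number $\varepsilon$ in place of $S$. It gives $\|u\|_{L^2(U_1')}\le C\varepsilon^{\theta_1}\|u\|$ for $u$ in the spectral subspace $\varepsilon/2<S\le\varepsilon$. Since $\theta_1>1-\theta_2$, we can sum over dyadic $\varepsilon$. So restriction extends to a bounded map $\mathcal K_{1-\theta_2}\to L^2(U_1';\mathcal H)$, which commutes with $A$. Let $\tilde K(\cdot,y)$ be the image of $v(y)$.
\end{proof}

\begin{lemma}\label{start}
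Let $g_1(0)=g_2(0)=I$. Let $K$ be a bisolution on the part of $\{\min(x_n,y_n)<0,\ x\ne y\}$ near $(0,0)$, with $|K|\le C|x-y|^{-n}$. Given $\epsilon>0$, for all small $\delta$ it extends as a bisolution to $\{|x|,|y|<\delta,\ |x-y|>\epsilon\delta\}$, where $|K|\le C_\epsilon\delta^{-n}$.
\end{lemma}

\begin{proof}
Dilate by $1/\delta$, so that the metrics tend to the Euclidean one. Take a hyperplane not parallel to $\{x_n=0\}$. Let $\vartheta$ be the angle around its intersection with $\{x_n=0\}$, normalized so that $\{x_n>0\}=\{0<\vartheta<\pi\}$. Its two sides are $H_1=\{\vartheta_0-\pi<\vartheta<\vartheta_0\}$ and $H_2=\{\vartheta_0<\vartheta<\vartheta_0+\pi\}$. Let $U_j'\Subset H_j$ and put $\vartheta_1=1-\vartheta/\pi$, $\vartheta_2=\vartheta/\pi$. Then $\inf_{U_1'}\vartheta_1+\inf_{U_2'}\vartheta_2>1$.

Off the axis, the Euclidean metric is conformal to $d\vartheta^2+g_{\mathbb H^{n-1}}$. Let $\varpi=\log\cosh\operatorname{dist}(\cdot,o)$ on $\mathbb H^{n-1}$. This function is proper, and its gradient and Hessian are bounded. Hence, for small $\eta>0$,
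\[
\phi_j=(1-4\eta)\vartheta_j+\eta\vartheta_j^2-\eta-\eta^2\varpi
\]
is a Carleman weight, with $\phi_j<1$, on $\{0<\vartheta_j<1+\eta\}$. Choose $\chi_j$ compactly supported in this set and equal to $1$ near the compact set $\{\phi_j\ge0,\ 0<\vartheta_j\le1\}$. Choose a connected $U_j\Subset H_j\cup\{x_n>0\}$ containing $U_j'$ and $\supp\chi_j$, and let $\omega_j=U_j\cap\{x_n<0\}$. For small $\eta$ the exponents have sum greater than $1$, and the closure of the cross misses the diagonal. For small $\delta$, Lemma \ref{cross} extends $K$ to $U_1'\times U_2'$, with a uniform constant.

Finitely many such products, with convex factors, cover $\{|x|,|y|\le1,\ |x-y|\ge\epsilon\}$. If two of the sets $H_1\times H_2$ meet, they have a common point $(x,y)$ with $x_n\ne y_n$. Both then contain $(x+s(x-y),y-s(x-y))$ for all $s\ge0$, and hence a common point with $\min(x_n,y_n)<0$. We take the convex sets $U_j'$ large enough to include these finitely many points. The extensions then agree on the overlaps, by unique continuation. Interior estimates give the pointwise bound.
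\end{proof}

\begin{lemma}\label{hartogs}
Let $\rho$ be smooth near $(x_0,y_0)$, with $\rho(x_0,y_0)=1$ and $\rho(x,y)-1\ge\phi_1(x)+\phi_2(y)$. Here $\phi_j$ is a Carleman weight for $g_j$, and $\phi_1(x_0)=\phi_2(y_0)=0$. Then a bisolution defined on the side $\{\rho>1\}$ extends to a neighborhood of $(x_0,y_0)$.
\end{lemma}

\begin{proof}
In each factor use centered coordinates in which $\phi_j=x_n$. For a small $c>0$, the function $\tilde\phi=x_n-c|x|^2$ is a Carleman weight on $|x|<2c$. For $0<\eta\ll c^3$ put
\begin{gather*}
U=\{|x'|<c,\ -\eta<x_n<2\eta\},\qquad\omega=U\cap\{x_n>\eta+\eta^3\},\\
U'=\{|x'|<\eta^2,\ -\eta^3<x_n<2\eta\}.
\end{gather*}
Take $\chi$ supported in $U\cap\{x_n<\eta+3\eta^3\}$ and equal to $1$ for $|x'|\le c/2$, $-\eta+\eta^3\le x_n\le\eta+2\eta^3$. Up to errors $O(\eta^3)$, we have $\tilde\phi\le\eta-c\eta^2$ on $\supp\chi$, $\tilde\phi\le-\eta-c\eta^2$ on $\supp d\chi\setminus\omega$, and $\tilde\phi\ge0$ on $U'$. An affine function of $\tilde\phi$ thus yields the exponent $\frac12+\frac12c\eta+O(\eta^2)>\frac12$.

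The closure of the cross lies in $\{\rho>1\}$, so Lemma \ref{cross} applies. The segment $\{(0,se_n);\ 0<s<2\eta\}$ lies in $\{\rho>1\}$. By unique continuation along it, $\tilde K=K$ on the side $\{\rho>1\}$ near $(x_0,y_0)$.
\end{proof}

\subsection{Extension of an isometry across a hypersurface}

\begin{proposition}\label{local}
Let $g_1,g_2$ be metrics near $0\in\mathbb R^n$ that agree for $x_n<0$. Let $G_1,G_2$ be $(A,\beta)$-kernels for them that agree for $x_n,y_n<0$, $x\ne y$, and suppose that $A^{d_n}\beta\ne0$. Then near $0$ there is an isometry from $g_1$ to $g_2$ which is the identity for $x_n\le0$.
\end{proposition}

\begin{proof}
We may assume that $g_j(0)=I$. Let the algebra $\mathcal A$ and the fundamental solution $\Gamma$ of $P_1$ be as in (F6).

\smallskip\noindent\textbf{Step 1. Transfer of solutions.}
Let $Ju$ consist of $u$, $\partial u$ and the trace-free part of the matrix $\partial^2u$. Solve the Dirichlet problem for $P_1$ in a small ball, with the homogeneous harmonic polynomials of degree at most $2$ as data. Rescaled to the unit ball, this is a small perturbation of the Euclidean problem. We obtain $\mathcal A$-valued solutions $u^0,\dots,u^N$ of $P_1u=0$ for which the square matrix $(Ju^i(0))$ is invertible over $\mathcal A$. After taking $\mathcal A$-linear combinations, it is the identity. Near $0$ we then have the following property.

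\smallskip\noindent$\mathbf{(J)}$ If $Du=\sum_{|\alpha|\le2}(\partial^\alpha u)c_\alpha$ has $\mathcal H$-valued coefficients and a trace-free second order part, then each $c_\alpha$ is a combination of the $Du^i$ with fixed smooth $\mathcal A$-valued coefficients.
\smallskip

Suppose that $P_1v=0$ outside a compact set, and that the cutoff $\chi$ equals $1$ near this set. Put
\[
\nu[v]=P_1((1-\chi)v)\,d\mu_{g_1},\qquad v^{\rm reg}=(1-\chi)v-\int\Gamma(\cdot,x')\,\nu[v](dx').
\]
Then $P_1v^{\rm reg}=0$. By Green's formula, $v^{\rm reg}$ does not depend on $\chi$, and neither does $\int u\,\nu[v]$ when $P_1u=0$. If $v=\Gamma(\cdot,y)c+v_1$, with $c\in\mathcal H$ and $P_1v_1=0$ everywhere, these two quantities are $v_1$ and $u(y)c$.

Define the bisolution $K$ by $K=G_1$ for $y_n<0$ and $K=G_2$ for $x_n<0$. Extend it by Lemma \ref{start} with $\epsilon=1/4$. For $y$ near $0$ and $\mathcal A$-valued solutions $u$ of $P_1u=0$, set
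\[
Tu(y)=\int u\,\nu[K(\cdot,y)].
\]
Then $P_2Tu=0$, and $Tu=u\beta$ for $y_n\le0$. We subtract from $K$ the bisolution $K(\cdot,y)^{\rm reg}$. This leaves $T$ unchanged, and now $K=\Gamma\beta$ for $y_n<0$.

Define $a_0(x,y)\in\mathcal H$ and $a_1(x,y)\in\mathcal H^n$ by
\[
Tu^i(y)=u^i(x)a_0+\partial u^i(x)\cdot a_1,\quad0\le i\le n .
\]
Then $a_1(y,y)=0$ for $y_n\le0$, and $\partial_ya_1=-\partial_xa_1=I\beta$ at $(0,0)$. So the $n$ equations $\langle a_1,\beta\rangle=0$ define a local diffeomorphism $y=y(x)$, equal to the identity for $x_n\le0$. We pull back $g_2$, $Tu$ and the second variable of $K$ by this map, and we write $a_k(y)$ for $a_k(y,y)$. We then have $\langle a_1,\beta\rangle=0$.

Choose $\gamma>0$ so that the matrix $h=\gamma g_2^{-1}-g_1^{-1}$ is trace-free. Put
\begin{gather*}
a=(u^0)^{-1}Tu^0,\qquad Du=\gamma P_2(ua)-(P_1u)a,\\
W(x,y)=K(x,y)-\Gamma(x,y)a(y).
\end{gather*}
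The second order coefficient of $D$ is $-ha$. For $y_n\le0$, $W$ and the coefficients of $D$ vanish. Moreover
\begin{equation}\label{eqW}
P_{1,x}W=0,\qquad\gamma P_{2,y}W=-D_y\Gamma .
\end{equation}
In Steps 2--6 we prove that $D=0$ near $0$.

\smallskip\noindent\textbf{Step 2. A family of tubes.}
We shall fix, in this order, a large number $L=L(n)$, a small $b>0$ and a small $\delta>0$. Dilate the coordinates by $1/\delta$, and multiply the metrics by $\delta^{-2}$, the operator $A$ by $\delta^2$ and the kernels by $\delta^{n-2}$. We keep the same notation. On $|y|\le1$ the metrics now tend smoothly to the Euclidean one as $\delta\to0$. By flatness at $0$, $h$ and the coefficients of $D$ are $O(\delta^\infty)$, with all their derivatives. Set
\begin{gather*}
s(y)=y_n+|y'|^2-2y_n^2-b,\\
Y=\{-b<y_n<1/4,\ s<3b\},\qquad\Lambda=\{y\in Y;\ y_n\ge0,\ s\le2b\}.
\end{gather*}
The set $Y$ is a connected neighborhood of $0$ of diameter $O(\sqrt b)$, and $\Lambda$ is compact. For $\tau\ge1/b$ put
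\begin{gather*}
\varsigma=\tau^{-1}\log(1+e^{\tau s}),\qquad r=\varsigma^{4n+24},\qquad\ell=s_++\tau^{-1},\\
\sigma=r/\ell,\qquad\kappa=r^2/\ell .
\end{gather*}
As $\tau\to\infty$, $\varsigma$ decreases to $s_+$. On $Y$ we have $\varsigma\le\ell\le4b$, so that
\begin{equation}\label{sizes}
\sigma\le r^{3/4},\qquad r^2\le4b\kappa .
\end{equation}
As a function of $s$, $\log r$ is concave, its derivative is comparable to $\ell^{-1}$, and its $k$-th derivative is $O(\ell^{-k})$. Constants $c$, $C$ and those in $O(\cdot)$ may depend on $L$, but not on $b,\delta,\tau$. The sign $\lesssim$ allows a factor $C_b\delta^{-C}$ independent of $\tau$.

Let $\hat g=r^{-2}g_1$ and let $\rho(x,y)$ be its distance. The curvature of $\hat g$ on a plane $\Pi$ is
\[
r^2\big(\sec_{g_1}(\Pi)+\tr_\Pi\nabla^2\log r-|(\nabla\log r)^{\Pi^\perp}|^2\big).
\]
If $\Pi$ makes a small angle with $e_n$, then $\tr_\Pi\nabla^2s\le-1$. For the other planes the last term dominates, when $b$ is small. Hence, within $\hat g$-distance $3L$ of $Y$,
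\begin{equation}\label{curv}
-C\sigma^2\le\sec_{\hat g}\le-c\kappa .
\end{equation}

By the \emph{chart at} $y_0\in Y$ we mean affine coordinates centered at $y_0$ with $\hat g(y_0)=I$. On its ball of radius $3L$ the functions $r$ and $\ell$ are nearly constant, and in each $C^k$ norm
\begin{equation}\label{chart}
r(x)/r(y_0)=e^{-\lambda\cdot x}+O(r),\qquad\hat g=e^{2\lambda\cdot x}I+O(r),
\end{equation}
for a vector $\lambda=O(\sigma)$. Consider the following assertion, in which $|D|$ denotes the size of the coefficients of $D$.

\smallskip\noindent$\mathbf{(H_\tau)}$ $K$ extends as a bisolution to $\{|x|<1,\ y\in Y,\ \rho>1\}$, and on $Y$
\begin{equation}\label{boot}
|h|+|\partial h|\le r^{(n+1)/2},\qquad|D|\le r^{(n-1)/2}.
\end{equation}

Apply Lemma \ref{start} with $\epsilon$ small in terms of $b$. For small $\delta$ it shows that $(H_{1/b})$ holds. It also shows that, for all $\tau$, $K$ is defined where $s(y)\ge b$ and $\rho>1/2$, and that $|W|\lesssim1$ there. The set of $\tau$ satisfying $(H_\tau)$ is a closed interval. We now assume $(H_\tau)$ and prove $(H_{\tau'})$ for some $\tau'>\tau$.

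In the charts, \eqref{sizes} and \eqref{boot} show that the contravariant tensor $\hat h=r^2h$ satisfies
\begin{equation}\label{hath}
\hat h=O(r^{3/2}),\qquad\partial\hat h=O(r^{3/2}\sigma)=O(r^2).
\end{equation}

\smallskip\noindent\textbf{Step 3. Crossing the boundary of the tube.}
Let $\rho(x_0,y_0)=1$. At the midpoint of the geodesic from $y_0$ to $x_0$, exponentiate the normal hyperplane. Let $\phi$ be the signed $\hat g$-distance to this hypersurface, with $\phi(x_0)=1/2$. With $\phi_1=\phi-\frac12$ and $\phi_2=-\phi-\frac12$, we have $\rho-1\ge\phi_1(x)+\phi_2(y)$ near $(x_0,y_0)$.

The Hessians of $\phi_1$ at $x_0$ and of $\phi_2$ at $y_0$ annihilate $\nabla\phi$. By \eqref{curv} and the Riccati comparison theorem, they are at least $c\kappa$ on its orthogonal complement. So their traces on all planes are at least $c\kappa$. If we pass to the metric with inverse $\hat g^{-1}+\hat h$, which is conformal to $g_2$, the Hessian of $\phi_2$ changes by $O(r^2)$, by \eqref{hath}. In view of \eqref{sizes}, $\phi_j$ is a Carleman weight for $g_j$ when $b$ is small.

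Lemma \ref{hartogs} extends $K$ across each point of $\{\rho=1\}$. The local extensions agree in a collar, by unique continuation. Outside the compact set $\Lambda$ either $y_n<0$ or $s>b$, and there $K$ is already available for all values of $\tau$. So the extension required in $(H_{\tau'})$ exists for $\tau'$ close to $\tau$, and $W$ is smooth up to $\rho=1$.

\smallskip\noindent\textbf{Step 4. Two estimates at fixed $y$.}
For $y\in Y$ we have
\begin{equation}\label{out}
W(\cdot,y)^{\rm reg}=0,\qquad\int u\,\nu[W(\cdot,y)]=Tu(y)-u(y)a(y).
\end{equation}
Indeed, $K(\cdot,y)^{\rm reg}$ and $\int u\,\nu[K(\cdot,y)]-Tu(y)$ are annihilated by $P_{2,y}$ and vanish for $y_n<0$.

Let $\zeta$ be a smooth function of $s(y)$, equal to $1$ for $s\le b$ and to $0$ for $s\ge2b$. Put
\[
w=\zeta(y)\,(r(x)r(y))^{(n-2)/2}\,W .
\]
It vanishes for $y\notin\Lambda$. In Steps 4 and 5, gradients, norms and measures refer to $\hat g$. Let
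\[
\nh w=\nabla_yw+\mathsf P\nabla_xw,
\]
where $\mathsf P$ is parallel transport from $x$ to $y$ along the geodesic. The sign $\perp$ denotes the component normal to this geodesic. Fix $y=y_0$ and let $\mathsf N^2=\int_{1<\rho<L}(|w|^2+|dw|^2)$, where $d$ is the differential in $(x,y)$. We claim that $|dw|\le C\mathsf N$ on $\rho=L$ and that, with integration in $x$ only,
\begin{align}
\int_{\rho=L}|\nh w|^2&\le C_0L^{1-n}\int_{1<\rho<4}|\nh w|^2+Cr^2\mathsf N^2,\label{fa}\\
\int_{1<\rho<L}(|w|^2+|\nabla_xw|^2)&\le C\int_{1<\rho<L}|(\nabla_xw)^\perp|^2.\label{fb}
\end{align}
Here $C_0$ depends only on $n$.

Work in the chart at $y_0$. Let $\mathcal O$ be the space of Euclidean harmonic functions on $|x|>7/4$ that are $O(|x|^{1-n})$ at infinity. For $v_0\in\mathcal O$, let $\mathsf d(v_0)\in\mathcal H^n$ be its dipole moment. Expansion in spherical harmonics gives
\begin{equation}\label{decay}
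|\mathsf d(v_0)|+\sup_{|x|\ge3}|x|^{n-1}|v_0(x)|\le C(n)\|v_0\|_{L^2(2<|x|<3)} .
\end{equation}
Let $v$ be the value at $y_0$ of $\zeta(y)(r(y_0)r(y))^{(n-2)/2}W(\cdot,y)$, or of one of its first derivatives in $y$. By \eqref{out}, $v^{\rm reg}=0$ and $\int u^0\nu[v]=0$. Take $d\chi$ supported in $5/4<|x|<7/4$. For $|x|\ge2$, $v(x)$ is then the integral of the kernel $\Gamma(x,x')u^0(x')^{-1}u^0(y_0)$ against a measure of total mass zero.

Let $E$ be the Euclidean fundamental solution. By (F6), the $x'$-gradient of this kernel, rescaled to the chart, equals $\partial_{x'}E(x-x')+\mathsf c+O(r)$ in $C^1$. The constant $\mathsf c\in\mathcal A^n$ is zero for $n\ge3$. For $n=2$ it comes from the logarithm and is $O(r|\log r|)$. Using interior estimates to bound $\nu[v]$, we find $v_0\in\mathcal O$ such that
\begin{equation}\label{approx}
v=v_0+\mathsf c\cdot\mathsf d(v_0)+O(r)\|v\|_{L^2(1<\rho<2)}\quad\text{in }C^1(2\le|x|\le2L).
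\end{equation}
In particular $|w|+|dw|\le C\mathsf N$ in this region.

By \eqref{chart}, the parallel transport of $e_i$ from $0$ to $x$ is $V_i+O(r)$, where
\[
V_i=e_i-\lambda_ix+\big(x_i\lambda-(\lambda\cdot x)e_i\big).
\]
This field is the sum of a translation, a dilation and a rotation. So $V_i\cdot\partial_x$ preserves $\mathcal O$, and $\mathsf d(V_i\cdot\partial_xv_0)=O(\sigma)|\mathsf d(v_0)|$. Since $\sigma|\mathsf c|=O(r)$, formulas \eqref{chart} and \eqref{approx} give $v_1\in\mathcal O^n$ with
\[
e^{(n-2)\lambda\cdot x/2}\,\nh w=v_1+\mathsf c\cdot\mathsf d(v_1)+O(r)\mathsf N,\quad2\le|x|\le2L .
\]
For small $b$ we have $|\mathsf c|\le L^{1-n}$, and \eqref{fa} follows from \eqref{decay}.

For \eqref{fb}, use $\hat g$-normal coordinates at $y_0$, which differ from the chart by $O(\sigma)$. The conformal transformation law of the Laplacian and \eqref{eqW} give
\begin{equation}\label{eqx}
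|\Delta_{\hat g,x}w|\le Cr|w|.
\end{equation}
In these coordinates $\hat g=I+O(r)$, by \eqref{curv}. So on $1<\rho<L$, $w$ differs in $H^1$ by $O(r)\|w\|_{H^1}$ from the Euclidean harmonic function $w_0$ with the same boundary values. In each degree $k\ge1$, the angle between $\rho^k$ and $\rho^{2-n-k}$ in $L^2(1,L)$ is bounded below independently of $k$. Therefore
\[
\|w_0\|_{H^1}\le C\|(\nabla w_0)^\perp\|_{L^2}+C\|\overline{w_0}\|_{L^2(3<\rho<4)},
\]
where the bar denotes the spherical mean. Elements of $\mathcal O$ have zero means. By \eqref{approx}, the last term is thus $O(\sigma+|\mathsf c|)\|w\|_{H^1}$. It is absorbed for small $b$, and \eqref{fb} follows.

\smallskip\noindent\textbf{Step 5. The energy estimate.}
On $1\le\rho\le L$ consider the ultrahyperbolic symbol
\[
Q(\xi,\eta)=|\xi|^2-\frac{|\eta|^2+\hat h(\eta,\eta)}{1+\hat h(d_y\rho,d_y\rho)}=Q_0+Q_1,\qquad Q_0=|\xi|^2-|\eta|^2 .
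\]
It is chosen so that $Q(d\rho)=0$. We view $Q$ also as a map from covectors to vectors, and set $X=Q\,d\rho$ and $\Box=\Div Q\,d$. By \eqref{hath}, \eqref{eqx} and the same transformation law in $y$,
\[
|\Box w|\le Cr(|w|+|dw|)+C|\mathsf f|,\qquad\mathsf f=r(x)^{\frac{n-2}2}r(y)^{\frac{n+2}2}\,\gamma P_{2,y}(\zeta W).
\]
By \eqref{eqW}, \eqref{boot} and the bound for $W$ where $s\ge b$, we have $|\mathsf f|\lesssim r^{(n+1)/2}$. The measure in $y$ is comparable to $r^{-n}dy$, so $\iint_{1<\rho<L}|\mathsf f|^2\lesssim1$.

The vector field $\mathcal J=\langle Xw,Q\,dw\rangle-\frac12Q(dw)X$ satisfies $d\rho(\mathcal J)=|Xw|^2$ and
\begin{equation}\label{div}
\Div\mathcal J=\langle Xw,\Box w\rangle-\tfrac12(\Div X)Q(dw)+\tfrac14\{Q,\{Q,\rho\}\}(dw).
\end{equation}
The braces are Poisson brackets, and quadratic forms are summed over the components in $\mathcal H$. Up to $O(r)|dw|$, $Xw$ is the component of $\nh w$ along the geodesic. Also $|Q(dw)|\le C(|\nh w|+r|dw|)|dw|$. By \eqref{curv}, the Laplacians of $\rho$ in $x$ and in $y$ differ by $O(\sigma^2)$, so $\Div X=O(r)$. The first two terms in \eqref{div} are thus bounded by $C\mathsf e$, where
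\[
\mathsf e=|\nh w|\big(r|w|+r|dw|+|\mathsf f|\big)+r^2(|w|^2+|dw|^2)+|\mathsf f|^2 .
\]

The quantity $\frac14\{Q_0,\{Q_0,\rho\}\}(dw)$ is the Hessian of $\rho$ evaluated on $(\nabla_xw,-\nabla_yw)$. Let $\mathsf j$ be the Jacobi field with end values $-(\nabla_yw)^\perp$ and $(\nabla_xw)^\perp$. By the second variation formula and \eqref{curv}, this quantity is at least
\[
\int_0^\rho\big(|\mathsf j'|^2+c\kappa|\mathsf j|^2\big)\ge\frac1{2\rho}|(\nh w)^\perp|^2+c'\kappa|(\nabla_xw)^\perp|^2 .
\]

To estimate the effect of $Q_1$, use in the chart the variables $y$ and $z=x-y$, with dual variables $\theta=\xi+\eta$ and $\xi$. By \eqref{hath}, the coefficients of $Q_1$ are $O(r^{3/2})$ in $C^1$, and their $y$-derivatives at fixed $z$ are $O(r^2)$. In the double bracket, the term quadratic in $Q_1$ is $O(r^3)|dw|^2$. In the two terms linear in $Q_1$ we may replace $\rho$ by $|z|$ and $Q_0$ by $Q_e=2\xi\cdot\theta-|\theta|^2$, at a cost $O(r^{3/2}\sigma)|dw|^2$. Now
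\[
\{Q_e,\cdot\}=2(\xi-\theta)\cdot\partial_y+2\theta\cdot\partial_z,\qquad\{Q_e,|z|\}=2\theta\cdot z/|z| .
\]
So each remaining term contains either a $y$-derivative of $Q_1$ or a factor $\theta$. On $dw$ we have $|\theta|\le C|\nh w|+C\sigma|dw|$. The total effect of $Q_1$ is therefore at most $C\mathsf e$.

Let $\mathcal E(R)=\int_Y\int_{\rho=R}|Xw|^2$. Since $w$ has compact support in $y$, the divergence theorem gives, for $1\le R\le L$,
\begin{equation}\label{energy}
\mathcal E(R)+\iint_{R<\rho<L}\Big(\frac{|(\nh w)^\perp|^2}{2\rho}+c\kappa|(\nabla_xw)^\perp|^2\Big)\le\mathcal E(L)+C\iint\mathsf e .
\end{equation}
Here and below, unmarked integrals are over $1<\rho<L$. Using \eqref{energy} for $1\le R\le4$, and then \eqref{fa}, we get
\begin{align*}
\iint_{1<\rho<4}|\nh w|^2&\le20\,\mathcal E(L)+C\iint\mathsf e,\\
\mathcal E(L)&\le2C_0L^{1-n}\iint_{1<\rho<4}|\nh w|^2+C\iint\mathsf e .
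\end{align*}
We fix $L\ge10$ so large that $80C_0L^{1-n}\le1$. Then $\mathcal E(L)\le C\iint\mathsf e$. By \eqref{energy}, \eqref{fb} and the inequality $|dw|\le|\nh w|+2|\nabla_xw|$,
\[
\iint\big(|\nh w|^2+\kappa(|w|^2+|dw|^2)\big)\le C\iint\mathsf e .
\]
As $r^2\le4b\kappa$, for small $b$ we can absorb all terms involving $w$. We conclude that
\begin{equation}\label{final}
\iint r^2|w|^2\le C\iint|\mathsf f|^2\lesssim1 .
\end{equation}

\smallskip\noindent\textbf{Step 6. Improving \eqref{boot}.}
We return to the coordinates of Step 2. Let $\mathsf v(y)$ be the total variation of $\nu[W(\cdot,y)]$, with the cutoff of Step 4. By interior estimates and \eqref{final},
\[
\int_{Y\cap\{s<b\}}r^{2-n}\,\mathsf v^2\,dy\lesssim1 .
\]
Put $\mathcal Mu=ua_0+\partial u\cdot a_1$, and let $u$ be one of the $u^i$. Apply the second identity in \eqref{out} to $u$ minus the $\mathcal A$-multiple of $u^0$ with the same value at $y$. Then apply it to $u$ minus the combination of $u^0,\dots,u^n$ with the same $1$-jet at $y$. Since the measure is supported within distance $Cr$ of $y$, we obtain
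\[
|Tu-ua|\lesssim r\,\mathsf v,\qquad|Tu-\mathcal Mu|\lesssim r^2\,\mathsf v .
\]
The first inequality, used for $0\le i\le n$, also gives $|a_1|\lesssim r\,\mathsf v$.

These three functions vanish for $y_n\le0$ and do not depend on $\tau$, and their $C^k$ norms are $\lesssim1$. If $y\in Y$ and $s(y)\le b/2$, the ball $B$ of radius $\varsigma(y)/10$ about $y$ lies in $\{s<b\}$, and $r$ is comparable to $r(y)$ on it. Comparison with a Taylor polynomial gives, for any smooth $v$,
\[
|\partial^\alpha v(y)|\le C_k\big(\varsigma^{-3-n/2}\|v\|_{L^2(B)}+\varsigma^{k-3}\|v\|_{C^k}\big),\quad|\alpha|\le3<k .
\]
Since $\varsigma^{3+n/2}=r^{1/8}$, taking $k$ large yields, for $|\alpha|\le3$,
\[
|\partial^\alpha(Tu-ua)|+|\partial^\alpha a_1|\lesssim r^{\frac n2-\frac18},\qquad|\partial^\alpha(Tu-\mathcal Mu)|\lesssim r^{\frac n2+\frac78}.
\]
These bounds are trivial where $s>b/2$, so they hold on $Y$. As $Du^i=\gamma P_2(u^ia-Tu^i)$, property (J) gives
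\begin{equation}\label{imp1}
|D|+|h|+|\partial h|\lesssim r^{\frac n2-\frac18}.
\end{equation}

Next, the operator $\gamma P_2\mathcal M-\mathcal MP_1$ sends $u^i$ to $\gamma P_2(\mathcal Mu^i-Tu^i)$. Its third order coefficient is $-h\otimes a_1$. Together with its first derivatives, this coefficient is $\lesssim r^{n-1/4}\le r^{n/2+3/4}$. The second order coefficient is $-ha_0$ plus a linear expression in $a_1$ and $\partial a_1$ with scalar coefficients, and that expression is orthogonal to $\beta$. Remove the third order part. Then make the second order part trace-free by subtracting $(P_1u)c$, where $c(y)\perp\beta$ because $\tr h=0$. We apply (J) and take the scalar product with $\beta$. Since $a_0$ is close to $\beta$, we get
\begin{equation}\label{imp2}
|h|+|\partial h|\lesssim r^{\frac n2+\frac34}.
\end{equation}

By \eqref{imp1} and \eqref{imp2}, the inequalities \eqref{boot} hold with an extra factor $C_b\delta^{-C}r^{1/4}$ on the right. Where this factor exceeds $1/2$, $r$ is bounded below by a fixed power of $\delta$, while the left sides are $O(\delta^\infty)$. So if $\delta$ is small, independently of $\tau$, then \eqref{boot} holds on $Y$ with a factor $1/2$. With Step 3, this proves $(H_{\tau'})$ for $\tau'$ near $\tau$.

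Consequently $(H_\tau)$ holds for all $\tau\ge1/b$. Letting $\tau\to\infty$, we get $h=0$ and $D=0$ on $Y\cap\{s<0\}$, which is a neighborhood of $0$.

\smallskip\noindent\textbf{Step 7. The conformal factor.}
We now have $g_2=\gamma g_1$ near $0$. With $q=\gamma^{(n-2)/4}$,
\[
\gamma\Delta_{g_2}v=q^{-1}\big(\Delta_{g_1}(qv)-v\Delta_{g_1}q\big).
\]
The first order part of the equation $D=0$ says that $qa$ is constant, hence equal to $\beta$. Its zero order part then reads
\[
(\Delta_{g_1}q)\beta=q(1-\gamma)A\beta .
\]
If $n=2$, then $q=1$ and $A\beta\ne0$, so $\gamma=1$. If $n\ge3$, then $|\Delta_{g_1}(q-1)|\le C|q-1|$ and $q=1$ for $y_n<0$. Unique continuation again gives $\gamma=1$.
\end{proof}

\subsection{Proof of Theorem \ref{kernel}}

Fix a connected nonempty open set $O_0\Subset O$. The map $x\mapsto G_j(x,\cdot)|_{O_0}$ is injective on $M_j$. Indeed, if $x\ne x'$ had the same image, unique continuation on the connected set $M_j\setminus\{x,x'\}$ would give $G_j(x,\cdot)=G_j(x',\cdot)$ there. But only one of these functions is unbounded near $x$.

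Let $\mathcal U\subset M_1$ be the union of the open sets that carry a local isometry $F$ into $M_2$ with
\begin{equation}\label{label}
G_1(x,\cdot)=G_2(F(x),\cdot)\quad\text{on }O_0 .
\end{equation}
By injectivity, these maps fit together into one injective map $F$ on $\mathcal U$, which is the identity on $O$. Let $\Omega$ be the component of $\mathcal U$ containing $O_0$. Unique continuation in $y$ gives $G_1(x,y)=G_2(F(x),F(y))$ for distinct $x,y\in\Omega$.

Suppose that $\Omega\ne M_1$. Then there is a geodesic ball $B\subset\Omega$, of radius less than the injectivity radius at its center $o$, with a point $x_*\in\partial B\cap\partial\Omega$. On $B$ we have $F=\exp_{F(o)}\circ\,dF_o\circ\exp_o^{-1}$. Since $M_2$ is complete, this formula extends $F|_B$ smoothly past $x_*$. By continuity the differential at $x_*$ is isometric, so the extension is a diffeomorphism near $x_*$. Pull back $g_2$ and $G_2$ by it and flatten $\partial B$. Proposition \ref{local} gives an isometry $\tilde F$ near $x_*$ that agrees with $F$ on $B$.

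We have $x_*\notin\overline{O_0}$. Since $F$ is injective and is the identity on $O$, also $\tilde F(x_*)\notin\overline{O_0}$. Unique continuation in $x$ now shows that $\tilde F$ satisfies \eqref{label} near $x_*$. Hence $x_*\in\Omega$, a contradiction.

Thus $F$ is an injective local isometry on all of $M_1$. As $M_1$ is complete, $F$ is a covering map, and so it is onto. \qed

\section{Additional comments}\label{comments}

\subsection{Sharpness of the assumptions}

If $\psi$ is a polynomial, the data depend only on $(O,g)$. For $n=2$, compare the hyperbolic plane with a conformal perturbation of nonconstant curvature, compactly supported away from $O$. Both spectra lie in some $[t_0,\infty)$ with $t_0>0$, and the Green functions coincide. So \eqref{data} holds with $\psi_1=\psi_2=\min(1/t,1/t_0)$. This is why $\mathcal P_2$ contains $1/t$.

Next let
\[
\psi(t)=e^{-\xi}\sin\pi\Big(\xi-\frac{n-1}2\Big),\qquad\xi=\sqrt{t+(n-1)^2/4}.
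\]
This admissible function vanishes exactly at the points $k(k+n-1)$, $k\ge0$. Hence $\psi(\Delta_g)=0$ on both $\mathbb S^n$ and $\mathbb{RP}^n$, and uniqueness fails. Yet $\psi$ would satisfy (a) if $\sqrt t$ were replaced by $t^a$, and (b) if $t^{-1/2}$ were replaced by $t^{-a}$, for any $a>1/2$.

Finally, multiply the Fourier transform of $(1+\xi^2)^{-\alpha}$ by an even cutoff equal to $1$ near $0$ and supported in $(-1,1)$. The result is the Fourier transform of $\psi(\xi^2)$, where $\psi$ is entire and differs from $(1+t)^{-\alpha}$ by a Schwartz function on $[0,\infty)$. By finite speed of propagation, its data depend only on the $1$-neighborhood of $O$. So the bound in a sector cannot be replaced by symbol estimates.

We do not claim that uniqueness fails for every symbol that violates both (a) and (b). As in \cite{CO}, the metric on $O$ is assumed to be known.

\subsection{Integer powers}

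Let $p_t$ be the heat kernel and let $k\ge1$ be an integer. Suppose that the kernels $G^{(i)}=\frac1{(i-1)!}\int_0^\infty t^{i-1}p_t\,dt$, $1\le i\le k$, are locally integrable. Then $(G^{(1)},\dots,G^{(k)})$ is an $(A,\beta)$-kernel with $\beta=(1,0,\dots,0)$ and $Av=(0,v_1,\dots,v_{k-1})$. On $O\times O$ all its components are obtained from the last one by applying $\Delta_g$. By Theorem \ref{kernel}, within this class of complete manifolds the local data for $\Delta_g^{-k}$ determine $(M,g)$, unless $(n,k)=(2,1)$. For $k=1$ this is a smooth counterpart of the real analytic Green function argument in \cite{LTU}.

\appendix
\section{}\label{app}

\subsection{Functions of bounded type}

The substitution $z=\xi^2$ identifies $\mathcal N$ with the meromorphic functions of bounded type in $\Im\xi>0$. For the following facts see \cite[Chapters 6 and 7]{Bo} and \cite[Lectures 14--16]{Le}.

\noindent(F1) A holomorphic function with nonnegative imaginary part is of bounded type. This applies to $\xi\hat m(\xi^2)$ when $m\ge0$.

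\noindent(F2) (Fatou) A function of bounded type has finite nontangential limits at almost every real point.

\noindent(F3) (Ahlfors-Heins) If $f\not\equiv0$ is of bounded type, there is $c\in\mathbb R$ such that $R^{-1}\log|f(Re^{i\vartheta})|\to c\sin\vartheta$ as $R\to\infty$, for almost every $\vartheta\in(0,\pi)$.

\noindent(F4) (Krein) An entire function of bounded type in the upper and lower half-planes is of exponential type.

\subsection{Elliptic equations with an operator frequency}

A \emph{Carleman weight} for $g$ is a smooth real function $\phi$, with $d\phi\ne0$, whose Hessian has positive trace on every $2$-plane containing $\nabla\phi$. This is H\"ormander's subellipticity condition for $\Delta_g$. It depends only on the conformal class of $g$.

\noindent(F5) (\cite[Chapter VIII]{Ho}) If $\phi$ is a Carleman weight near a compact set, then
\[
\tau\|e^{\tau\phi}v\|_{L^2}\le C\|e^{\tau\phi}\Delta_gv\|_{L^2}
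\]
for all large $\tau$ and all smooth $v$ supported in that set. The constants are uniform under small smooth perturbations of $g$.

Carleman estimates and interior $L^2$ estimates extend componentwise to Hilbert space valued functions. So elliptic regularity and unique continuation hold for equations with a real scalar elliptic principal part and smooth operator-valued lower order terms.

Let $\mathcal A$ be the closed commutative algebra generated by $A$ and the identity. Let $\Delta_D$ be the Dirichlet Laplacian on a ball so small that its first eigenvalue exceeds $\|A\|$. The kernel $\Gamma$ of $\sum_{k\ge0}A^k\Delta_D^{-k-1}$ is a symmetric $\mathcal A$-valued fundamental solution of $\Delta_g-A$. Hadamard's parametrix construction \cite[Section 17.4]{Ho3} applies without change and gives the following.

\noindent(F6) Near the diagonal, $\Gamma=d_g^{2-n}U_1+U_2\log d_g+U_3$, where $d_g$ is the distance and the $U_i$ are smooth and $\mathcal A$-valued. The leading singularity is that of the Euclidean fundamental solution. If $G$ is an $(A,\beta)$-kernel, then $G-\Gamma\beta$ is smooth, because it is annihilated by $\Delta_{g,x}+\Delta_{g,y}-2A$.

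\begin{thebibliography}{99}
\bibitem{BS} D. Berger and R. L. Schilling, \emph{On the unique continuation principle for a class of translation invariant nonlocal operators}, arXiv:2604.02357.
\bibitem{Bo} R. P. Boas, \emph{Entire functions}, Academic Press, 1954.
\bibitem{CJLT} L. Chen, Y. Jiang, H. Liu and L. Tao, \emph{Determining Schr\"odinger potentials on Riemannian manifolds}, arXiv:2609.18711.
\bibitem{CO} M. Choulli and E. M. Ouhabaz, \emph{Fractional anisotropic Calder\'on problem on complete Riemannian manifolds}, arXiv:2303.03764.
\bibitem{DGP} S. Das, T. Ghosh and S. Pramanik, \emph{Anisotropic Calder\'on problem for a logarithmic Schr\"odinger operator of order $2+$ on closed Riemannian manifolds}, arXiv:2511.02409.
\bibitem{Fe} A. Feizmohammadi, \emph{Fractional Calder\'on problem on a closed Riemannian manifold}, arXiv:2110.07500.
\bibitem{FGKU} A. Feizmohammadi, T. Ghosh, K. Krupchyk and G. Uhlmann, \emph{Fractional anisotropic Calder\'on problem on closed Riemannian manifolds}, arXiv:2112.03480.
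\bibitem{FKU} A. Feizmohammadi, K. Krupchyk and G. Uhlmann, \emph{Fractional Calder\'on problem with a potential}, arXiv:2610.06766.
\bibitem{Ho} L. H\"ormander, \emph{Linear partial differential operators}, Springer, 1963.
\bibitem{Ho3} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.
\bibitem{LTU} M. Lassas, M. Taylor and G. Uhlmann, \emph{The Dirichlet-to-Neumann map for complete Riemannian manifolds with boundary}, Comm. Anal. Geom. 11 (2003), 207--221.
\bibitem{LU} M. Lassas and G. Uhlmann, \emph{On determining a Riemannian manifold from the Dirichlet-to-Neumann map}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001), 771--787.
\bibitem{LW} M. Lassas and R. Wu, \emph{Determining complete Riemannian manifolds from local space-time}, arXiv:2611.35468.
\bibitem{Le} B. Ya. Levin, \emph{Lectures on entire functions}, Amer. Math. Soc., 1996.
\bibitem{OA} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, September 2026, github.com/openai/math.
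\bibitem{Pr} S. Pramanik, \emph{Anisotropic Calder\'on problem for a non-local second order elliptic operator}, arXiv:2505.12255.
\bibitem{SSV} R. L. Schilling, R. Song and Z. Vondra\v cek, \emph{Bernstein functions}, 2nd ed., De Gruyter, 2012.
\end{thebibliography}

\end{document}
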